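# Non-perturbative Particle Structure of the Massive Thirring Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the low-lying spectrum and the two-body scattering of the massive Thirring model constructed by Benfatto, Falco and Mastropietro, at small coupling of either sign and with all cutoffs removed. The fermion has an isolated mass shell. There is exactly one bound state in the attractive case and none in the repulsive case. In the even sectors, two-particle scattering states exhaust the continuum up to almost four fermion masses. The perturbation series of the elastic $S$-matrix converges. The proof uses reflection positivity and analyticity in the coupling to turn order-by-order properties of Feynman graphs into exact statements.

## I. Introduction

The particles and scattering amplitudes of the massive Thirring model are believed to be known exactly, but much less has been proved. Benfatto, Falco and Mastropietro [1,2] constructed the model at small coupling from a Grassmann integral and verified the Osterwalder–Schrader axioms. Their bound on the two-point function is $e^{-c\sqrt{|x|}}$, which gives neither a mass gap nor particles. They later proved Coleman's equivalence with the sine-Gordon model for a mass term in finite volume [3]. On the sine-Gordon side, the infinite-volume equivalence is known at the free fermion point [4]. A recent construction at the marginal point gives a gap but leaves the one-particle shell open [5].

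Here we show that the theory of [1,2] describes particles which scatter. We find its spectrum below the multi-particle thresholds, prove two-particle asymptotic completeness, and show that the elastic amplitudes are the sums of their perturbation series. To our knowledge these results are new for the Thirring model.

The closest earlier results concern other models. For weakly coupled $P(\phi)_2$, the isolated shell is due to Glimm, Jaffe and Spencer [6], two-particle completeness to Spencer and Zirilli [7], and the bound state analysis to Dimock and Eckmann [8]. There the series for the $S$-matrix was shown to be asymptotic [9]. Iagolnitzer and Magnen [10] treated the asymptotically free Gross–Neveu model, which excludes the one-flavour case considered here. Fröhlich and Seiler [11] treated the Thirring–Schwinger model, where an additional interaction gives the boson a mass.

Those works obtain exponential bounds from a cluster expansion. We obtain them from complex analysis, and we need irreducible kernels only in perturbation theory.

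## II. The exact solution

We first recall the predictions. Coleman [12] relates the model to sine-Gordon with squared frequency $\beta$. Put $\xi=\beta/(8\pi-\beta)$. In the normalization (2) below, $1/\xi=1+\lambda/\pi+O(\lambda^2)$. Semiclassical quantization and the Bethe ansatz [13] give a fermion and an antifermion of mass $M$, and neutral bound states of masses

$$M_n=2M\sin(n\pi\xi/2),\qquad 1\le n<1/\xi. \tag{1}$$

For small $\lambda$ this means one bound state if $\lambda>0$ and none if $\lambda<0$. The bootstrap [14] then gives an $S$-matrix.

The Bethe ansatz uses a different regularization from the functional integral, and the bootstrap assumes the particle content. Neither is used below.

## III. Non-perturbative mass spectrum

Let $\psi^\pm_{x,\omega}$, $\omega=\pm$, be Grassmann fields and let $\rho_\omega=\psi^+_\omega\psi^-_\omega$. The generating functional is

$$e^{W_N(\varphi)}=\frac1{\mathcal N}\int P_N(d\psi)\,\exp\int dx\,\big[-\lambda Z_N^2\rho_+\rho_-+\varphi^+\psi^-+\psi^+\varphi^-\big]. \tag{2}$$

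The Gaussian integration $P_N$ has propagator $\chi(\gamma^{-N}|k|)\,Z_N^{-1}(-ik_0+k_1\sigma_3+\mu_N\sigma_1)^{-1}$, where $\gamma>1$ and $\chi$ is a Gevrey cutoff function. An infrared cutoff and an auxiliary lattice are understood, as in [2]. Our $\lambda$ is that of [2], and twice that of [1].

Theorem 1 of [2] says that, for small real $\lambda$ and suitable $Z_N,\mu_N$, the Schwinger functions converge at non-coinciding points and satisfy the Osterwalder–Schrader axioms. We normalize the running field strength and mass to $1$ on the unit scale. Another choice only rescales the fields and the unit of length. Let $H$, $P$ and $Q$ be the energy, momentum and charge of the reconstructed Wightman theory [15].

**Theorem 1.** *Given $0<\varepsilon<1/10$, there are $\lambda_\varepsilon>0$ and a function $M(\lambda)=1+O(\lambda)$, holomorphic in $|\lambda|<\lambda_\varepsilon$, such that for real $|\lambda|<\lambda_\varepsilon$:*

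1. *Each of the sectors $Q=\pm1$ contains exactly one particle of mass $M$, and no other mass spectrum below $(3-\varepsilon)M$.*
2. *There is no mass spectrum below $(3-\varepsilon)M$ for $|Q|=3$, and none below $(4-\varepsilon)M$ for $|Q|\ge4$.*

In particular the two-point function is $O(e^{-M|x|})$ at large distance, and Haag–Ruelle theory [16] provides scattering states.

The idea is as follows. For complex $\lambda$, the Euclidean construction controls the resolvent $(H-z)^{-1}$ at negative energies. For real $\lambda$, positivity controls it at all non-real $z$. Interpolation shows that its expansion converges for $|\lambda|<c|\mathrm{Im}\,z|$. The coefficients of its irreducible parts have no singularity below the multi-particle threshold. Their logarithms are subharmonic and $\log|\mathrm{Im}\,z|$ is integrable, so these parts converge on the real axis too.

The proofs are in the appendices. Besides the theorem just quoted, we need the Euclidean bounds of [2] for complex $\lambda$. They are stated there for real $\lambda$. Appendix A derives the extension from the multiscale estimates of [2,17], which we quote and do not reprove.

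## IV. Bound state and completeness

**Theorem 2.** *Under the hypotheses of Theorem 1, the subspace with $Q\in\{0,\pm2\}$ and mass below $(4-\varepsilon)M$ is the direct sum of:*

1. *the vacuum;*
2. *the two-particle scattering states of fermions and antifermions in this mass range, either incoming or outgoing;*
3. *if and only if $\lambda>0$, one neutral particle, of mass*

$$M_b=2M\Big(1-\frac{\lambda^2}{8}+O(\lambda^3)\Big). \tag{3}$$

Thus the mass gap is exactly $M$. The continuum in this range is absolutely continuous, and no eigenvalue lies inside it or at its threshold. Formula (3) agrees with (1) to the order shown.

## V. Convergent $S$-matrix

Let $k>0$ be the momentum of either particle in the centre-of-mass frame. In the neutral sector the $S$-matrix is a $2\times2$ matrix $S_0(k)$, indexed by the direction of the fermion. In the sectors $Q=\pm2$ it is a number $S_{\pm2}(k)$.

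**Theorem 3.** *Under the same hypotheses, let $2\sqrt{1+k^2}<4-\varepsilon$. Then $S_0(k)$ and $S_{\pm2}(k)$ are unitary. At fixed $k$, $S_{\pm2}$ extends holomorphically to $|\lambda|<\lambda_\varepsilon$, and $S_0$ to $|\lambda|<\min(\lambda_\varepsilon,c_\varepsilon k)$, with $c_\varepsilon>0$. For real $\lambda$, uniformly in $k$,*

$$S_0(k)=1+\frac{i\lambda}{2k-i\lambda}\begin{pmatrix}1&1\\1&1\end{pmatrix}+O(\lambda). \tag{4}$$

The perturbation series therefore converges to the exact amplitude. By (4), a slow fermion and antifermion are almost totally reflected for every small $\lambda\ne0$, so the scattering is non-trivial. Formula (4) also shows that the radius of convergence of $S_0$ cannot be uniform at threshold.

## VI. Conclusions

The functional integral of [1,2] has the low-lying particle content predicted by the exact solution. The results are restricted to small coupling, and we do not prove completeness for three or more particles. We also do not prove that the amplitudes equal those of [14]. In the elastic region, Theorem 3 reduces that question to an identity between power series.

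## Appendix A. Complex coupling

We use the two-constants theorem in the following form. Let $f$ be holomorphic in $|\lambda|<\lambda_0$, with values in a Banach space. Suppose $\|f\|\le A$ on the real diameter and $\|f\|\le AL$ in the disc, with $L\ge1$. Then

$$\|f(\lambda)\|\le A\,L^{2|\lambda|/\lambda_0}. \tag{A1}$$

Indeed, $\log\|f\|$ is subharmonic, and in a half-disc the harmonic measure of the semicircle is at most $(4/\pi)\arctan(|\lambda|/\lambda_0)$.

**Proposition 1.** *There are $\lambda_0,c>0$ such that all truncated Schwinger functions are holomorphic in $|\lambda|<\lambda_0$. They are locally uniform limits in $\lambda$ of the cutoff functions. If the points are at mutual distances at least $d$, then*

$$|G^T_{2n}(x_1,\dots,x_{2n})|\le C_{n,d}\,e^{-c\sqrt{\mathrm{diam}(x_1,\dots,x_{2n})}}. \tag{A2}$$

*Proof.* In [2, §2] the fields are integrated scale by scale, from $N$ down to the scale of the mass. The remaining scales are integrated in one step. Step $j$ produces a coupling $\lambda_j$ and renormalizations $Z_j,\mu_j$. We use two results of that analysis.

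(a) The truncated functions are sums over trees. Each term is a monomial in the $\lambda_j$, multiplied by integrals of single-scale propagators and their determinants. If all the numbers $|\lambda_j|$, $|Z_{j-1}/Z_j-1|$ and $|\mu_{j-1}/\mu_j-1|$ are at most $\varepsilon_0$, the sum converges absolutely, uniformly in the cutoffs, and obeys (A2).

(b) The flow is $\lambda_{j-1}=\lambda_j+\beta_j(\lambda_j,\dots,\lambda_N)$. The function $\beta_j=O(\bar\lambda^2)$ and the two ratios, which are $1+O(\bar\lambda)$, are power series in the $\lambda_i$. They converge for $\bar\lambda=\sup|\lambda_i|\le\varepsilon_1$. For some $\theta>0$,

$$|\partial\beta_j/\partial\lambda_i|\le C\bar\lambda\,\gamma^{-\theta(i-j)},\qquad |\beta_j(\lambda,\dots,\lambda)|\le C\lambda^2\gamma^{-\theta(N-j)} .$$

The last bound is the vanishing of the Beta function for real $\lambda$ [17].

The tree estimates use only the moduli of the couplings, the Gram–Hadamard inequality, and upper bounds on the single-scale propagators and their derivatives. The first two are insensitive to phases. The propagators are rational in the $Z_j$ and $\mu_j$. With $Z_0=\mu_0=1$ we have $\mu_j=e^{O(j\varepsilon_0)}$ for $j\ge0$. Hence $|k^2+\mu_j^2|\ge c\gamma^{2j}$ on scale $j$, also for complex parameters, and the last step has mass $1+O(\varepsilon_0)$. So (a) holds for complex parameters, and each term is holomorphic in them.

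It remains to control the complex flow. Applying (A1) to $\beta_j(\lambda,\dots,\lambda)/\lambda^2$ gives

$$|\beta_j(\lambda,\dots,\lambda)|\le C|\lambda|^2\gamma^{-\theta(N-j)/2},\qquad |\lambda|\le\varepsilon_1/4 .$$

Also,

$$|\lambda_{j-1}-\lambda_j|\le|\beta_j(\lambda_j,\dots,\lambda_j)|+C\bar\lambda\sum_{i>j}\gamma^{-\theta(i-j)}|\lambda_i-\lambda_j| .$$

Induction gives $|\lambda_{j-1}-\lambda_j|\le C_1|\lambda|^2\gamma^{-\theta(N-j)/2}$ for small complex $\lambda$, so the hypotheses of (a) hold. The conditions $Z_0=\mu_0=1$ define $Z_N,\mu_N$ holomorphically. The cutoff functions are thus holomorphic and obey (A2). They converge for real $\lambda$, and Vitali's theorem finishes the proof. ∎

## Appendix B. From Euclidean to real energies

Fix $\varepsilon$, put $\delta=\varepsilon/100$, and let the total momentum satisfy $|p|\le\delta$. Constants may depend on $\varepsilon$ but not on $p$. It suffices to prove the theorems with $\varepsilon$ replaced by a fixed multiple. Write $e_0(k)=\sqrt{1+k^2}$.

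### Sources and probes

A *source* $X$ is a product of fields smeared with $C_c^\infty$ functions having disjoint supports in $x_0>0$. Let $\Psi_X$ be its Osterwalder–Schrader vector, with the vacuum component removed. These vectors are total in the complement of the vacuum.

For $t\ge0$, the function $F_{XY}(t,y)=\langle\Psi_X,e^{-tH-iyP}\Psi_Y\rangle$ is a sum of products of truncated functions. In each product, at least one factor involves both sources. So $F_{XY}$ is holomorphic in $\lambda$ and is $O(e^{-c\sqrt{t+|y|}})$.

For real $\lambda$, Fourier transformation in $y$ defines, for every $p$, the Hilbert space of total momentum $p$ and its Hamiltonian $H_p\ge0$. For $\mathrm{Re}\,z<0$,

$$R_{XY}(z):=\int_0^\infty\! dt\int\! dy\;e^{tz+ipy}F_{XY}(t,y)=\langle\Psi_X(p),(H_p-z)^{-1}\Psi_Y(p)\rangle. \tag{B1}$$

The integral also defines $R_{XY}$ for complex $\lambda$.

We work in one charge sector at a time. For $|Q|\le2$ we choose a *probe* $J$ which, at $\lambda=0$, creates the lowest states. Let $f_1,f_2\ge0$ be products of a function of time and an even function of space, with disjoint time supports. Take their spatial supports so small that the spatial Fourier transforms are positive for $|k|\le3$.

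- For $Q=\pm1$, $J$ is the field $\psi^\pm_+(f_1)$, normalized so that $R_{JJ}=(e_0(p)-z)^{-1}$ at $\lambda=0$. Put $\mathfrak h=\mathbb C$.
- For $Q=0,\pm2$, take two such fields with the appropriate charges, smeared with $f_1,f_2$ and displaced in space by $\pm y/2$. Fourier transformation in $y$ gives them momenta $k_{1,2}=p/2\pm q$. Restrict $q$ to $\mathcal B=[-q_*,q_*]$, where $e_0(q_*)=2-\varepsilon/8$, and divide by the free one-particle amplitudes. This defines $J$ on $\mathfrak h=L^2(\mathcal B)$, or on its odd subspace if $Q=\pm2$. Normalize it so that, at $\lambda=0$, $R_{JJ}=(E_0(q)-z)^{-1}$ with $E_0=e_0(k_1)+e_0(k_2)$.

In the second case, let $\mathfrak A$ be the Banach algebra of operators on $\mathfrak h$ of the following form: multiplication by a $C^3$ function, plus an integral operator whose kernel has three continuous derivatives in each variable. We measure $R_{JJ}$ in $\mathfrak A$, and $R_{XJ},R_{JY}$ in $C^3(\mathcal B)$. Products of two-point functions give the multiplication part of $R_{JJ}$. The truncated four-point function gives its kernel.

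### Two lemmas on analytic functions

Let $\mathcal O=\{-1<\mathrm{Re}\,z<4,\ |\mathrm{Im}\,z|<1\}$. The first lemma is a quantitative form of the Bernstein–Siciak theorem on separate analyticity [18].

**Lemma 1.** *There is $c>0$, independent of the sources, such that $R_{XY},R_{XJ},R_{JY},R_{JJ}$ continue holomorphically to $\{z\in\mathcal O,\ |\lambda|<c|\mathrm{Im}\,z|\}$. They are bounded there by $A|\mathrm{Im}\,z|^{-b}$, for some $A,b$.*

*Proof.* Put $z=-u^2$ with $u=(1+\zeta)/(1-\zeta)$. This maps $|\zeta|<1$ onto $\mathbb C\setminus[0,\infty)$. Expand $R=\sum_j R_j(\lambda)\zeta^j$.

The disc $|\zeta|\le1/4$ is mapped into $\mathrm{Re}\,z<0$. Hence $\|R_j\|\le A4^j$ for $|\lambda|<\lambda_0$.

For real $\lambda$, use $|E-z|\ge(\mathrm{Re}\,u)^2\ge(1-|\zeta|)^2/4$ for $E\ge0$. By (B1) and Cauchy's estimate, the coefficients of $R_{XY}$ are at most $A(1+j)^2$.

For a two-particle probe, apply these two bounds before Fourier transformation in the relative positions $y,y'$. The direct and exchange parts of $R_{JJ}$ are resolvent matrix elements in the tensor square of the Hilbert space. The connected part is the full matrix element minus these. By (A2), all the vectors involved have norms bounded uniformly in $y,y'$. So for real $\lambda$ each part has coefficients bounded by

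$$A\min\big\{(1+j)^2,\;4^je^{-c\sqrt L}\big\},$$

where $L$ is $|y-y'|$, $|y+y'|$ or $|y|+|y'|$ respectively. For $R_{XJ}$ and $R_{JY}$ the same holds with $L=|y|$. Multiply by $(1+L)^6$ and integrate, splitting at $L=Cj^2$. This gives $\|R_j\|\le A(1+j)^{b}$ in the required norms.

Now (A1) gives $\|R_j(\lambda)\|\le A(1+j)^b\,16^{j|\lambda|/\lambda_0}$. For $|\lambda|\le c(1-|\zeta|)$ the series therefore converges and is bounded by a power of $(1-|\zeta|)^{-1}$. Finally, $1-|\zeta|\ge c|\mathrm{Im}\,z|$ on $\mathcal O$. ∎

Define the Feshbach–Schur quantities

$$h=R_{JJ}^{-1},\quad \ell_X=R_{XJ}h,\quad \ell'_Y=hR_{JY},\quad s_{XY}=R_{XY}-R_{XJ}hR_{JY}.$$

They satisfy

$$R_{XY}=s_{XY}+\ell_X\,h^{-1}\ell'_Y. \tag{B2}$$

For $|Q|\ge3$ there is no probe, and $s_{XY}=R_{XY}$.

At $\lambda=0$, $h$ is bounded on $\mathcal O$. Schwarz's lemma and a Neumann series then show that the four quantities are holomorphic, and bounded by a power of $|\mathrm{Im}\,z|^{-1}$, in a region $|\lambda|<c|\mathrm{Im}\,z|^a$. The constants $c,a$ depend on $J$ but not on $X,Y$.

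The next lemma uses Hartogs' device of treating the logarithms of Taylor coefficients as subharmonic functions.

**Lemma 2.** *Let $f=\sum_n\lambda^nf_n(z)$ be holomorphic in $\{z\in\mathcal O,\ |\lambda|<c|\mathrm{Im}\,z|^a\}$, with $\|f\|\le A|\mathrm{Im}\,z|^{-b}$. Suppose that every $f_n$ extends holomorphically to a neighbourhood of a closed disc of radius $\rho$ and centre $z_0$, contained in $\mathcal O$. Then*

$$\|f_n(z_0)\|\le A(2/\rho)^b\,\big[c^{-1}(2/\rho)^a\big]^n .$$

*Proof.* By Cauchy's estimate,

$$\log\|f_n(z)\|\le\log A-n\log c-(b+an)\log|\mathrm{Im}\,z| .$$

The left side is subharmonic in the disc. The mean of $\log|\mathrm{Im}\,z|$ over any circle of radius $\rho$ is at least $\log(\rho/2)$. The mean value inequality gives the claim. ∎

Put $\tau=3$ for $|Q|=1,3$, and $\tau=4$ otherwise. Appendix C proves the following statement, which concerns perturbation theory only.

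**Lemma 3.** *The Taylor coefficients of $h,\ell_X,\ell'_Y,s_{XY}$ extend holomorphically to $\mathcal O\cap\{\mathrm{Re}\,z<\tau-\varepsilon/2\}$.*

Lemmas 2 and 3 give our main tool.

**Proposition 2.** *There is $\lambda_\varepsilon>0$, independent of $X,Y,p$, such that $h,\ell_X,\ell'_Y,s_{XY}$ are bounded and holomorphic for $|\lambda|<\lambda_\varepsilon$ and $z$ in*

$$\mathcal O_\varepsilon=\{-\tfrac12<\mathrm{Re}\,z<\tau-\varepsilon,\ |\mathrm{Im}\,z|<\tfrac12\}.$$

*For real $\lambda$, the identities $hR_{JJ}=1$ and (B2) hold at every non-real $z\in\mathcal O_\varepsilon$.*

The identities hold where $|\lambda|<c|\mathrm{Im}\,z|^a$, and extend by analytic continuation in $z$. The four functions are also continuous in $p$, since all the bounds are uniform in $p$.

## Appendix C. Feynman graphs: proof of Lemma 3

All series in this appendix are formal. "Holomorphic" refers to each coefficient.

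**Step 1: local vertices.** Let $g$ be the free propagator of mass $1$. Write $g=g_s+g_r$, where $g_s$ is $g$ times a $C_c^\infty$ function equal to $1$ near the origin. Then $g_r$ is smooth, all its derivatives are $O(e^{-|x|})$, and $\hat g_r-\hat g$ is entire.

We claim that every Taylor coefficient of a Schwinger function is a finite sum of graphs with lines $g_r$. Their vertices are even, charge conserving distributions, with compact support in the differences of their arguments.

At fixed order and fixed $N$, remove the infrared cutoff and the lattice. This is harmless because the mass is non-zero. By rotation, parity and charge symmetry, there are three renormalized constants: the mass, the field strength and the quartic coupling, all defined at zero momentum. The perturbative renormalization theorem for massive models [19] says the following. If the Taylor coefficients of these constants converge as $N\to\infty$, so do those of all connected amputated functions in momentum space, with uniform polynomial bounds on every derivative.

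The constants do converge, by induction on the order. Suppose they converge below order $n$. The order $n$ Schwinger functions are then a convergent term, plus the three order $n$ constants multiplying the corresponding first variations of the free theory. These variations are linearly independent at non-coinciding points. The sum converges there by Proposition 1, so the three constants converge too.

Now move $Z_N-1$ and $Z_N\mu_N-1$ into local quadratic vertices, and regard $\chi$ as a mollifier on the $\psi^-$ legs of the quartic vertex and of the sources. Let $\mathcal V_s$ be the effective potential obtained by integrating with $g_s$ alone. It is recovered from the full effective potential by a Gaussian integration with covariance $-g_r$. Since $\hat g_r$ is a Schwartz function, $\mathcal V_s$ converges order by order.

The limit kernels have compact support. Indeed, $g_s$ has compact support, and away from the origin the mollifier and its derivatives are smaller than any power of $\gamma^{-N}$. Sources enter $\mathcal V_s$ through the compactly supported shift $g_s\varphi$. Integrating with $g_r$ proves the claim.

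**Step 2: cuts.** A *cut* of a connected graph is a partition of its vertices into two sets. Its *size* is the number of lines joining them. Let complex energies $w_i$ with zero sum, and real spatial momenta, enter at the external vertices.

The amplitude is holomorphic wherever, for every cut, the energy crossing it has real part smaller in modulus than the size of the cut. Its derivatives are polynomially bounded when the real parts stay in a compact subset of this region. To see this, write the times of the vertices as $t_i$ and use

$$\sum_iw_it_i=\int ds\sum_{t_i>s}w_i,\qquad \sum_{\text{lines }ij}|t_i-t_j|=\int ds\;(\text{size of the cut at time }s).$$

The decay of the lines thus dominates the exponential weight, and leaves exponential decay in all directions.

Let $U,U'$ be sources or probes. In a graph for $F_{UU'}$, merge the vertices attached to $U$ into one root, and those attached to $U'$ into another. The vacuum subtraction leaves exactly the graphs that are now connected.

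The two fields of a probe stay at bounded time distance, so only cuts that keep them together matter. If the graph connects these two fields, the amplitude decays exponentially in their separation and is smooth in $q$. Otherwise it factorizes and gives a multiplication operator.

A vertex attached to both roots contributes only for bounded $t$, hence an entire function of $z$. We may also extend the integral (B1) to $t<0$, since this adds a function holomorphic for $\mathrm{Re}\,z>-1$.

A cut between the roots has size at least $|Q|$, and its size has the parity of $Q$. This proves the lemma for $|Q|\ge3$. For $|Q|\le2$ we shall show that

$$R_{UU'}=I_{UU'}+\alpha_U\,m^{-1}\alpha'_{U'}, \tag{C1}$$

with $I,\alpha,\alpha',m$ holomorphic. Here $m$ acts on $\mathfrak h$, and at order zero it equals $e_0(p)-z$ or $E_0(q)-z$.

**Step 3: one particle.** A cut between the ends of an irreducible self-energy graph has size at least $3$. So the self-energy is holomorphic for $|\mathrm{Re}\,w|<3$. In $-1<\mathrm{Re}\,w<3$, the function $\hat g_r$ has one pole, at $w=e_0(k)$, with residue of rank one. Sum the Dyson series first over the regular part of $\hat g_r$, then over the pole. The dressed line becomes

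$$\Gamma(w,k)=\frac{u(k)v(k)}{e(k)-w}+\text{holomorphic},$$

where $u$ is a column, $v$ is a row, and $e=e_0+O(\lambda)$.

For $Q=\pm1$, cutting the graphs at all one-line cuts between the roots gives $R_{UU'}=I_{UU'}+A_U\Gamma(z,p)A'_{U'}$. The factors $I,A,A'$ have only cuts of size at least $3$ between their ends. This is (C1), with $m=e(p)-z$.

**Step 4: two particles.** Let $Q=0,\pm2$. For $\mathrm{Re}\,z<2$, all the $R_{UU'}$ are holomorphic and $R_{JJ}$ is invertible at order zero. So it suffices to treat the strip $2-\varepsilon/16<\mathrm{Re}\,z<4-\varepsilon/2$.

Cutting at all two-line cuts between the roots gives the Bethe–Salpeter expansion

$$R_{UU'}=I_{UU'}+A_U(\Pi+\Pi K\Pi+\cdots)A'_{U'} .$$

Here $\Pi$ integrates over two dressed lines, with momenta $p/2\pm q$, $q\in\mathbb R$, and energies $z/2\pm\nu$, $\nu\in i\mathbb R$. The cuts of $I,A,A',K$ that carry energy are of three kinds:

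- A cut between the incoming and outgoing sides has size at least $4$ and carries energy $z$.
- A cut separating one leg has size at least $3$, since self-energies belong to $\Gamma$. It carries energy $z/2\pm\nu$ or $z/2\pm\nu'$.
- A cut of $K$ that groups an incoming with an outgoing leg has size at least $2$ and carries energy $\nu\pm\nu'$.

By Step 2, these kernels are holomorphic for $0<\mathrm{Re}\,z<4$ and $|\mathrm{Re}\,\nu|,|\mathrm{Re}\,\nu'|<1$.

We now continue $\Pi$ in $z$. For $q\notin\mathcal B$, the contour $\mathrm{Re}\,\nu=0$ meets no pole. For $q\in\mathcal B$, move it to $\mathrm{Re}\,\nu=1-\varepsilon/16$, crossing the pole $\nu=e(k_1)-z/2$ of the first line. By the choice of $q_*$ and $\delta$, the poles of both lines stay to the left of the new contour throughout the strip.

The residue contains $\Gamma(z-e(k_1),k_2)$, which has a pole at $z=E(q):=e(k_1)+e(k_2)$. In this pole term we may replace $\nu$ by $\nu_*=(e(k_1)-e(k_2))/2$. The error is holomorphic, because $\nu-\nu_*=(E(q)-z)/2$. Thus

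$$\Pi=\iota'\,(E(q)-z)^{-1}\iota+\Pi_{\rm reg}.$$

The maps $\iota,\iota'$ evaluate a kernel at $\nu_*$, for $q\in\mathcal B$, and contract it with the spinors $u,v$. For $Q=\pm2$ they send antisymmetric kernels to odd functions.

The form $\Pi_{\rm reg}$ is holomorphic in $z$ on the kernels just described. Its integrals converge because $\Gamma$ decays rapidly. Summing first over $\Pi_{\rm reg}$ gives (C1), with

$$m=E(q)-z-\iota K(1-\Pi_{\rm reg}K)^{-1}\iota'\in\mathfrak A .$$

**Step 5: inversion.** Consider

$$\mathcal M=\begin{pmatrix}I_{JJ}&\alpha_J\\ \alpha'_J&-m\end{pmatrix}.$$

At order zero its entries commute and $R_{JJ}=m^{-1}$, so its determinant is $-mR_{JJ}=-1$. Hence $\mathcal M^{-1}$ is holomorphic.

Put $x=(I_{XJ},\alpha_X)$ and $y=(I_{JY},\alpha'_Y)^T$. Block elimination gives

$$h=(\mathcal M^{-1})_{11},\quad \ell_X=(x\mathcal M^{-1})_1,\quad \ell'_Y=(\mathcal M^{-1}y)_1,\quad s_{XY}=I_{XY}-x\mathcal M^{-1}y .$$

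All four are holomorphic. ∎

## Appendix D. Proof of Theorems 1 and 2

**Theorem 1.** For $|Q|\ge3$, the function $R_{XY}=s_{XY}$ is holomorphic in $\mathcal O_\varepsilon$. So $H_p$ has no spectrum below $\tau-\varepsilon$.

For $Q=\pm1$, Proposition 2 gives $h=e_0(p)-z+O(\lambda)$. By Rouché's theorem, $h$ has one simple zero $e(p)$. This zero is holomorphic in $\lambda$, continuous in $p$, and real for real $\lambda$.

By (B2), the only possible singularity of $R_{XY}$ is a pole at $e(p)$, with residue proportional to $\ell_X\ell'_Y$. This residue has rank one, and it is non-zero for $X=Y=J$. So the spectrum of $H_p$ below $3-\varepsilon$ is one simple eigenvalue.

The joint spectrum of $(H,P)$ is Lorentz invariant. A boost takes any of its points with mass below $\tau-2\varepsilon$ into the region just studied. Hence $e(p)=\sqrt{M^2+p^2}$ with $M=e(0)$, and there is no other mass in that range. The masses for $Q=\pm1$ agree by TCP. ∎

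**Theorem 2.** From now on $e(k)=\sqrt{M^2+k^2}$ and $E(q)=e(k_1)+e(k_2)$. Define $k=k(z)$, with $\mathrm{Im}\,k\ge0$, by $E(k)=z$. Explicitly,

$$k^2=\frac{z^2}4\Big(1-\frac{4M^2}{z^2-p^2}\Big).$$

*Reduction to a two-body problem.* Let $D(z;q)$ be the multiplication part of $R_{JJ}$. It is built from two two-point functions. By Theorem 1 it contains the term $c(q)^2/(E(q)-z)$, where $c(q)>0$ is the amplitude with which $J$ creates the two particles.

The multiplication part of $h$ is $1/D=E_0(q)-z+O(\lambda)$. Its zero is therefore at $z=E(q)$, and by analyticity this remains true for complex $\lambda$. Dividing out this zero gives, near the interval $1\le z\le4-2\varepsilon$,

$$h=n\,(q^2-k^2+W)\,n. \tag{D1}$$

Here $n$ is a multiplication operator, bounded away from zero and positive for real $\lambda,z$. The operator $W=O(\lambda)$ is an integral operator in $\mathfrak A$. Both are holomorphic in $(\lambda,z)$. For real $z\le1$, $h$ is invertible, so there is no spectrum there.

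Put $r=(q^2-k^2)^{-1}$. We separate its threshold singularity as in [8]. For $\phi\in C^3(\mathcal B)$, write $\phi=\phi(0)+q\phi'(0)+q^2\phi_2$. Since $\phi_2\in C^1$, partial fractions give

$$\int_{\mathcal B}r\phi\,dq=\frac{i\pi}k\phi(0)+r'(\phi),\qquad |r'(\phi)|\le C\|\phi\|_{C^3}.$$

This bound holds uniformly up to the real $k$ axis, and the boundary values are continuous.

Consequently $T'=W-Wr'W+\cdots$ converges in $\mathfrak A$. The remaining rank one term can be summed exactly:

$$h^{-1}=n^{-1}(r-rTr)n^{-1},\qquad T=T'-\frac{i\pi\,T'(\cdot,0)\,T'(0,\cdot)}{\Delta},\qquad \Delta=k+i\pi T'(0,0). \tag{D2}$$

For $Q=\pm2$ the kernels are odd, so $T=T'$.

*Bound state.* Let $Q=0$. At first order, the kernel of $R_{JJ}$ comes from the graph with one quartic vertex. Its double pole at threshold identifies $W(0,0)$, at $p=k=0$ where $n(0)=1+O(\lambda)$, with the matrix element of $\lambda\int\rho_+\rho_-$ between free pairs at rest.

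At zero momentum, $\psi^-_\pm=(a\pm b^*)/\sqrt2$, where $a,b$ annihilate a fermion and an antifermion. The quartic monomial is invariant under this unitary change of variables. Its normal-ordered form is therefore $-a^*a\,b^*b$. With plane waves normalized to delta functions,

$$T'(0,0)=-\frac\lambda{2\pi}\big(1+O(|k|+|p|)\big)+O(\lambda^2). \tag{D3}$$

Every zero of $\Delta$ has $|k|\le C|\lambda|$. Taking $\delta$ smaller if necessary, (D3) places it within $|\lambda|/4$ of $i\lambda/2$. So for $\lambda<0$ there is no zero with $\mathrm{Im}\,k\ge0$. For $\lambda>0$ there is exactly one, by Rouché's theorem.

By (B2) and (D2), this zero gives a pole with non-zero residue of rank one, that is, a simple eigenvalue of $H_p$. The eigenvalue is continuous in $p$, and Lorentz invariance makes it a mass shell. At $p=0$ the zero is $k=i\lambda/2+O(\lambda^2)$. Then $M_b=2\sqrt{M^2+k^2}$ gives (3).

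There is no eigenvalue at threshold. Indeed, for $\lambda\neq0$ we have $T(\cdot,0)=kT'(\cdot,0)/\Delta=O(k)$, and likewise for $T(0,\cdot)$. Hence $R_{XY}=O(1/k)$, whereas an eigenvalue would give $1/k^2$.

*Completeness.* Above threshold, $R_{XY}$ has continuous boundary values, so the spectrum is absolutely continuous. Let the subscripts $\pm$ denote the values at $z\pm i0$, and take $k>0$. Then

$$r_+-r_-=\frac{i\pi}k(\delta_k+\delta_{-k}).$$

Since $s,\ell,\ell',n,W$ have no jump, the jump of $R_{XY}$ is

$$\ell_Xn^{-1}(1-r_+T_+)\,(r_+-r_-)\,(1-T_-r_-)n^{-1}\ell'_Y .$$

As a form in $X,Y$, this has rank at most $2$ for $Q=0$ and at most $1$ for $Q=\pm2$. These ranks bound the spectral multiplicity of $H_p$.

The incoming two-particle Haag–Ruelle states form an invariant subspace with exactly these multiplicities. Since the multiplicities are finite, this subspace exhausts the continuum. The same holds for the outgoing states. Lorentz invariance extends the result from $|p|\le\delta$ to all momenta. ∎

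## Appendix E. Proof of Theorem 3

Unitarity follows from Theorem 2. Let $\mathcal W_\pm$ be the two-particle Haag–Ruelle operators, and let $H_0$ be multiplication by $E(q)$. For smooth wave packets $f,g$ supported away from $q=0$, we first show that

$$\langle\mathcal W_\pm g,\;e^{itH}Je^{-itH_0}f\rangle\longrightarrow\langle g,cf\rangle\qquad(t\to\pm\infty). \tag{E1}$$

Replace $e^{-itH}\mathcal W_\pm g$ by its Haag–Ruelle approximant. By the reconstruction theorem, $Je^{-itH_0}f$ is also a two-field Wightman vector. Their scalar product is therefore a smeared four-point function.

The products of two-point functions give $\langle g,cf\rangle$. By spacelike clustering [16], the truncated part is the integral of a bounded kernel against $\bar g(q)f(q')e^{it(E(q)-E(q'))}$. This tends to zero by the Riemann–Lebesgue lemma, which proves (E1).

Take $f$ with energies inside the range of Theorem 2. By completeness, (E1) determines the weak limit of $e^{itH}Je^{-itH_0}f$ in that range. Components of $\Psi_X$ with other energies do not contribute to the Abel mean in $t$. Hence, at fixed total momentum,

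$$\langle\Psi_X,\mathcal W_\mp cf\rangle=\lim_{\eta\downarrow0}\int dq\,(\mp i\eta)\,R_{XJ}\big(E(q)\pm i\eta;\,q\big)\,f(q).$$

Now $R_{XJ}=\ell_Xn^{-1}(1-rT)\,rn^{-1}$. The last factor equals $nD$, and $\mp i\eta D\to c^2$. Therefore

$$\langle\Psi_X,\mathcal W_\mp f\rangle=\int dq\;v_\pm(q)\,n(q)c(q)\,f(q),\qquad v_\pm=\ell_Xn^{-1}(1-r_\pm T_\pm),$$

with all functions evaluated at $z=E(q)$. The factor $nc=(dE/d(q^2))^{1/2}$ is even in $q$.

The resolvent identity gives $v_+=v_-\big(1-(r_+-r_-)T_+\big)$. Since the vectors $\Psi_X$ are total, $\mathcal W_-=\mathcal W_+S$, with

$$S(q,q')=\delta_{qq'}-\frac{i\pi}k\,T_+(q,q'),\qquad q,q'=\pm k. \tag{E2}$$

For $Q=\pm2$, this matrix is restricted to odd vectors. Formula (E2) is continuous in $p$, so we may set $p=0$.

At fixed real $k$, the energy $z=2\sqrt{M(\lambda)^2+k^2}$ is holomorphic in $\lambda$, while $r_+$ does not depend on $\lambda$. So $T'$ is holomorphic in $\lambda$ and is $O(\lambda)$. This settles $Q=\pm2$. For $Q=0$, we have $\Delta\neq0$ when $|\lambda|<c_\varepsilon k$, which gives the stated disc.

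Finally, let $\lambda$ be real and put $w=T'(0,0)$. By (D2),

$$\Delta\,T(q,q')=kT'(q,q')+i\pi\big[wT'(q,q')-T'(q,0)T'(0,q')\big].$$

The bracket vanishes when $q=0$ or $q'=0$, so it is $O(\lambda^2k^2)$ at $q,q'=\pm k$. Moreover $T'(q,q')=w+O(\lambda k)$, and (D3) gives $|\Delta|\ge c(k+|\lambda|)$. Thus

$$\frac{i\pi}kT=\frac{i\pi w}{k+i\pi w}+O(\lambda)=-\frac{i\lambda}{2k-i\lambda}+O(\lambda).$$

Inserting this in (E2) gives (4). ∎

## References

[1] G. Benfatto, P. Falco, V. Mastropietro, *Non-perturbative anomalies in $d=2$ QFT*, arXiv:hep-th/0607043.

[2] G. Benfatto, P. Falco, V. Mastropietro, Commun. Math. Phys. **273**, 67 (2007); arXiv:hep-th/0606177.

[3] G. Benfatto, P. Falco, V. Mastropietro, Commun. Math. Phys. **285**, 713 (2009).

[4] R. Bauerschmidt, C. Webb, J. Eur. Math. Soc. **26**, 3137 (2024).

[5] D. Bhattacharya, *The marginal sine-Gordon field theory*, arXiv:2611.29024.

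[6] J. Glimm, A. Jaffe, T. Spencer, Ann. Math. **100**, 585 (1974).

[7] T. Spencer, F. Zirilli, Commun. Math. Phys. **49**, 1 (1976).

[8] J. Dimock, J.-P. Eckmann, Commun. Math. Phys. **51**, 41 (1976). See also B. Simon, Ann. Phys. **97**, 279 (1976).

[9] J.-P. Eckmann, H. Epstein, J. Fröhlich, Ann. Inst. H. Poincaré A **25**, 1 (1976); K. Osterwalder, R. Sénéor, Helv. Phys. Acta **49**, 525 (1976).

[10] D. Iagolnitzer, J. Magnen, Commun. Math. Phys. **111**, 81 (1987).

[11] J. Fröhlich, E. Seiler, Helv. Phys. Acta **49**, 889 (1976).

[12] S. Coleman, Phys. Rev. D **11**, 2088 (1975).

[13] R. Dashen, B. Hasslacher, A. Neveu, Phys. Rev. D **11**, 3424 (1975); H. Bergknoff, H. Thacker, Phys. Rev. D **19**, 3666 (1979).

[14] A. B. Zamolodchikov, Al. B. Zamolodchikov, Ann. Phys. **120**, 253 (1979).

[15] K. Osterwalder, R. Schrader, Commun. Math. Phys. **42**, 281 (1975).

[16] D. Ruelle, Helv. Phys. Acta **35**, 147 (1962); K. Hepp, Commun. Math. Phys. **1**, 95 (1965).

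[17] G. Benfatto, V. Mastropietro, Commun. Math. Phys. **258**, 609 (2005).

[18] J. Siciak, Ann. Polon. Math. **22**, 145 (1969).

[19] K. Hepp, Commun. Math. Phys. **2**, 301 (1966); J. Polchinski, Nucl. Phys. B **231**, 269 (1984); G. Keller, C. Kopper, Phys. Lett. B **273**, 323 (1991).
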